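# Infinitely many hyperbolic knots with the same trace field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many hyperbolic knots in $S^3$ whose complements are pairwise incommensurable and have the same trace field. This answers a question of Reid. The complements contain arbitrarily many disjoint totally geodesic punctured spheres, which answers a question of DeBlois, Gharagozlou and Hoffman.

## 1. Introduction

The trace field of a hyperbolic knot in $S^3$ is the number field generated by the traces of its holonomy group. It equals the invariant trace field, so it is a commensurability invariant [NR]. Chesebro and DeBlois recorded the following question in 2007 [CD1].

**Question (Reid).** Do there exist infinitely many hyperbolic knot complements in $S^3$ which share a trace field?

They also asked the weaker question of whether infinitely many knots have trace fields of bounded degree [CD1, §7].

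**Previous results.** Chesebro and DeBlois [CD1, CD2] constructed infinitely many incommensurable two-component links with trace field $\mathbb Q(i,\sqrt2)$. They also constructed infinitely many incommensurable one-cusped manifolds with this invariant trace field. Neither construction gave knots in $S^3$, and in 2024 no infinite family of knots with a common trace field was known [C+, §7]. By results of Hodgson and Jeon [J], such a family must have unbounded volume, so it cannot come from Dehn filling a fixed manifold.

Embedded totally geodesic surfaces in knot complements are also scarce. The known examples are Seifert surfaces, first found by Adams and Schoenfeld [AS], and the closed surfaces of DeBlois, Gharagozlou and Hoffman [DGH]. Question 8.6 of [DGH] asks whether a knot complement can contain a properly embedded non-compact totally geodesic surface that is not a Seifert surface.

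We answer all three questions affirmatively.

**Theorem.** *There is a number field $k$ and an infinite family of hyperbolic knots in $S^3$ such that:*

1. *every knot in the family has trace field $k$;*
2. *the complements are pairwise incommensurable;*
3. *for each $n$, all but finitely many of the complements contain $n$ disjoint, embedded, separating, totally geodesic 12-punctured spheres, with meridional punctures.*

The proof uses Dehn filling along sufficiently long slopes, so it does not identify $k$ explicitly.

**Method.** Neumann and Tsvietkova [NT] normalize cusp cross-sections so that meridians have length 1. They show that the invariant trace field is generated by parameters of arcs running between and along these cross-sections. We use the same normalization, and compute the field from cross-ratios of parabolic fixed points. When tangles are glued along totally geodesic punctured spheres, the field depends on which tangles occur, but not on their number or on the gluing isometries (Lemma 1).

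It therefore suffices to assemble infinitely many knots from finitely many such tangles. The difficulty is that the natural assemblies are doubles, and these give links. We overcome it in three steps.

* A 5-fold cyclic branched cover of a tangle from [CD1] has boundary $\mathbb H^2/\Gamma(5)$, which has icosahedral symmetry (§3).
* In an irregular branched cover, a suitable commutator of Dehn twists changes how the unbranched strands wind, but changes neither the ambient manifold nor the branched strands (§§4–5).
* This modification can be made hyperbolic (§6). It produces a tangle that permutes the twelve punctures by a 5-cycle. Together with icosahedral rotations, this lets us join all strands into one (§7).

The two polyhedral tangles from which we start are those of Chesebro and DeBlois. Rigid 2-orbifolds are a standard source of totally geodesic surfaces; see [AS]. Our commutator adapts the classical construction of Brunnian braids, and Lemma 6 follows Myers's method of inserting tangles cell by cell.

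## 2. Pieces and their fields

A *piece* is a connected, oriented, complete, finite-volume hyperbolic 3-manifold with totally geodesic boundary, possibly empty. A cusp that meets the boundary has an annular cross-section, whose core we call its *meridian*. As in [NT], we choose the cross-section on which the meridian has length 1. Every isometry between boundary components matches these cross-sections. Hence gluing finitely many pieces by orientation-reversing isometries of boundary components gives a piece, provided the result is connected.

For a non-compact piece $Z$, let $k(Z)$ be the field generated by the cross-ratios of its parabolic fixed points. Put one such point at $\infty$, with meridian $z\mapsto z+1$, and another at $0$. Then $1$ is also a parabolic fixed point, and the positions of the remaining ones are translation parameters in the sense of [NT]. So $k(Z)$ is the field generated by these parameters. If $\partial Z=\emptyset$, it is the invariant trace field ([NT, Theorems 3.3 and 3.4]; [NR, Theorem 2.4]).

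**Lemma 1.** *If $Z$ is obtained by gluing pieces $Z_i$ isometrically along non-compact boundary components, then $k(Z)$ is the compositum $k$ of the fields $k(Z_i)$.*

*Proof.* Clearly $k\subset k(Z)$. The universal cover of $Z$ is a tree of copies of the universal covers of the $Z_i$, and each parabolic point belongs to some copy. If three parabolic points of a copy lie in $k\cup\{\infty\}$, then all its parabolic points do. Adjacent copies share infinitely many parabolic points. Put three parabolic points of one copy at $0,1,\infty$ and induct along the tree. ∎

Call $\mathbb H^2/\mathrm{PSL}_2(\mathbb Z)$ the *modular orbifold*.

**Lemma 2.** *Let $Z$ be a piece and $Z\to\mathcal O$ a finite covering of orbifolds, with no geometry assumed on $\mathcal O$. Suppose a component $F$ of $\partial Z$ covers a component $F_0$ of $\partial\mathcal O$ which is a thrice-punctured sphere or the modular orbifold. Then the metric on $F$ is isotopic to the pullback of the hyperbolic metric of $F_0$.*

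*Proof.* Pullback to a finite cover is injective on Teichmüller space, so we may assume that the covering is regular. Each deck transformation extends to the double of $Z$. By Mostow–Prasad rigidity it preserves the lengths of closed geodesics. Closed geodesics of $F$ are geodesics of the double. Thus the deck group of $F\to F_0$ fixes the point of Teichmüller space represented by $F$. The fixed set of this group is the Teichmüller space of $F_0$, which is a point. ∎

A compact connected orientable 3-manifold with nonempty boundary is *excellent* if it is irreducible, boundary-irreducible, atoroidal, anannular, and not a ball. We use the following standard results.

**(M1)** [My, Theorem 1.1] A nonempty finite collection of disjoint proper arcs in a ball is homotopic, fixing endpoints, to one with excellent exterior.

**(M2)** [My, Lemma 2.1] Glue excellent manifolds along subsurfaces of their boundaries to form a connected orientable manifold. Suppose each component of the gluing surfaces has negative Euler characteristic, and no component of the rest of the boundaries is a disc. Then the result is excellent. (Myers assumes that these surfaces are incompressible. That follows from boundary-irreducibility and the absence of disc components.)

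**(T1)** [Mo, Th] An excellent manifold bounded by tori has finite-volume hyperbolic interior. If the double of a manifold along its boundary is finite-volume hyperbolic, then the manifold admits the structure of a piece. In particular, by doubling, all sufficiently long Dehn fillings of torus cusps of a piece are pieces.

**(T2)** [Mo] Let $P,P'$ be pants decompositions, with no curve in common, of a sphere $\Sigma$ with at least four punctures. Then $(\Sigma\times[0,1])\setminus(P\times0\cup P'\times1)$ is a piece. It is the convex core of a maximally cusped group given by Thurston's hyperbolization theorem.

We also use **Jordan's theorem**: a primitive permutation group of degree $n$ containing a $q$-cycle, with $q\le n-3$ prime, contains $A_n$.

## 3. An icosahedral cap

Let $X=\mathbb H^2/\Gamma(5)$. This is a 12-punctured sphere. The group $\mathrm{PSL}_2(\mathbb F_5)\cong A_5$ acts on it by orientation-preserving isometries, transitively on the punctures.

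**Lemma 3.** *Let $F$ be a four-punctured sphere that covers the modular orbifold with cusp widths $1,1,5,5$. The 5-fold cyclic cover of $F$ branched at the two cusps of width 5 is isometric to $X$.*

*Proof.* The covering is determined by a connected trivalent graph in $S^2$ with four vertices and with faces of lengths $1,1,5,5$. Each monogon is a loop attached to the rest of the graph by a bridge. If the two bridges end at the same vertex, the face lengths are $1,1,1,9$. Otherwise they end at two vertices joined by a double edge. The face lengths are then $1,1,2,8$ or $1,1,5,5$, according as the loops lie on the same side or on opposite sides of this digon. So the graph is unique, and $F=\mathbb H^2/\Gamma_1(5)$.

The homomorphism
$$\Gamma_1(5)\to\mathbb Z/5,\qquad \begin{pmatrix}a&b\\5c&d\end{pmatrix}\mapsto c,$$
is onto. It kills the parabolics of width 1, which are $\Gamma_0(5)$-conjugates of $z\mapsto z\pm1$. So it defines the cover in question. Conjugation by $\mathrm{diag}(5,1)$ takes its kernel to $\Gamma(5)$. ∎

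**Proposition 4.** *There are six disjoint proper arcs in a ball whose complement is a piece $C$ with boundary isometric to $X$. The normalized cusp annuli of $C$ have total area $126/25$.*

*Proof.* Pair the faces of a tetrahedron $0123$ by $\sigma:012\to123$ and $\tau:013\to023$. The quotient is orientable and has one vertex. The edge $03$ has degree 1. The other edges form one cycle of length 5:
$$01\xrightarrow{\tau}02\xrightarrow{\sigma}13\xrightarrow{\tau}23\xrightarrow{\sigma^{-1}}12\xrightarrow{\sigma^{-1}}01.$$
The vertex link has four triangles and four vertices, so it is a sphere.

The first edge relation kills $\tau$, and the second then kills $\sigma$. By the Poincaré conjecture the quotient is $S^3$. The complement of the degree-5 edge has group $\langle\sigma,\tau\mid\tau\rangle\cong\mathbb Z$, so this edge is an unknot. Removing a neighbourhood of the vertex leaves a ball with two arcs, and the arc of degree 5 is unknotted.

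Truncate the tetrahedron and collapse its six original edges to ideal vertices. Realize the result as a regular ideal octahedron. This is right-angled, so the face pairings make the complement of the two arcs a piece (compare [CD2, §2]). Its boundary consists of four ideal triangles glued without shear, and so covers the modular orbifold with widths $1,1,5,5$.

Let $C$ be the 5-fold cyclic cover branched along the unknotted arc. It is the complement of six arcs in a ball, and $\partial C\cong X$ by Lemma 3. Five arcs have degree 1 and one has degree 25. The cusp annulus of an arc of degree $d$ is a ring of $d$ squares, so its normalized area is $1/d$. ∎

## 4. A branched covering with large monodromy

**Proposition 5.** *There is a branched covering $p:M\to N$ of degree 12, with $M\cong N\cong S^2\times I$, having the following properties. Its branch set is the disjoint union of a graph $\Lambda$ and an arc $e$ joining the two boundary spheres.*

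1. *The preimage of $e$ consists of arcs $E_1,E_2,E_3,E_4$ with branching indices $1,1,5,5$. The pair $(M,E_3\cup E_4)$ is homeomorphic to $(S^2,\text{two points})\times I$.*
2. *The map $M\setminus p^{-1}(e)\to N\setminus e$ is an orbifold covering. The base has singular set $\Lambda$, and both its boundary components are modular orbifolds.*
3. *The monodromy group contains $A_{12}$.*

*Proof.* Pair the faces of the cube $[0,1]^3$ by
$$f_1(x,0,t)=(x,t,0),\qquad f_2(1,y,t)=(t,y,1),\qquad f_3(0,t,z)=(t,1,1-z).$$
Each map extends to an orientation-reversing symmetry of the cube that preserves the parity of the coordinate sum of vertices. The quotient $\Theta$ is orientable and has two vertices, one even and one odd.

The edges $[000,100]$ and $[101,111]$ have degree 1, with relations $f_1=1$ and $f_2=1$. The remaining edges form two cycles of length 5. One of them is
$$[000,001]\xrightarrow{f_1}[000,010]\xrightarrow{f_3}[011,111]\xrightarrow{f_2^{-1}}[110,111]\xrightarrow{f_3^{-1}}[011,010]\xrightarrow{f_3^{-1}}[000,001].$$
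Both vertex links have four triangles and four vertices, so they are spheres. The displayed relation kills $f_3$, so $\Theta\cong S^3$. The two edges of degree 5 form a knot with group $\langle f_1,f_2,f_3\mid f_1,f_2\rangle\cong\mathbb Z$, hence an unknot.

Divide the cube into 24 tetrahedra, each spanned by an edge, the centre of an adjacent face, and the centre of the cube. Label their vertices *even, odd, face, cube*. The labelling defines a branched covering of degree 12 from $\Theta$ to the double of a tetrahedron, which is $S^3$. The branching index is constantly 3 over the edges cube–even and cube–odd. It is constantly 2 over cube–face, face–even and face–odd.

Remove neighbourhoods of the even and odd vertices, upstairs and downstairs. Let $e$ be what remains of the edge even–odd. This gives a branched covering $M_0\to N_0$ satisfying (1) and (2).

We compute its monodromy. The sheets are the tetrahedra of one orientation class. They correspond to pairs $(v,F)$ with $v$ an even vertex of a face $F$. We take the class whose edge is $F\cap F'$, where $F'$ follows $F$ at $v$ in the cyclic order $x,y,z$ of normal directions. Put $v_0,v_1,v_2,v_3=000,110,101,011$. Number the pairs at $v_i$ as $3i+1,3i+2,3i+3$, in the order $x,y,z$. Loops around face–even, cube–even and cube–face act respectively as
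$$\begin{aligned}
a&=(1\ 11)(2\ 3)(4\ 12)(5\ 10)(6\ 8)(7\ 9),\\
b&=(1\ 2\ 3)(4\ 5\ 6)(7\ 8\ 9)(10\ 11\ 12),\\
c&=(1\ 10)(2\ 8)(3\ 6)(4\ 7)(5\ 11)(9\ 12).
\end{aligned}$$
Here $a$ applies the face pairing, $b$ rotates about $v$, and $c$ exchanges the even vertices of $F$. We read products from left to right. A loop around $e$ acts as
$$\mu=ba=(1\ 3\ 11\ 4\ 10)(5\ 8\ 7\ 6\ 12).$$

The even boundary sphere has monodromy $\langle a,b\rangle$, and the odd one has monodromy $\langle ca,bc\rangle$. These groups are centralized respectively by
$$\begin{aligned}
s&=(1\ 8)(2\ 9)(3\ 7)(4\ 12)(5\ 10)(6\ 11),\\
s'&=(1\ 5)(2\ 9)(3\ 8)(4\ 6)(7\ 11)(10\ 12).
\end{aligned}$$
So $s$ and $s'$ are deck transformations of the two boundary coverings.

Attach a mirror image of $N_0$ to each boundary sphere of $N_0$ by the identity. Attach mirror images of $M_0$ to $M_0$ by $s$ and $s'$. The resulting covering $p:M\to N$ still satisfies (1) and (2). Its monodromy group contains
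$$\begin{aligned}
scs&=(1\ 9)(2\ 4)(3\ 12)(5\ 8)(6\ 10)(7\ 11),\\
s'cs'&=(1\ 7)(2\ 10)(3\ 9)(4\ 8)(5\ 12)(6\ 11),
\end{aligned}$$
and therefore
$$\mu\cdot scs\cdot s'cs'=(1\ 5\ 12\ 4\ 11\ 10\ 3)(2\ 8\ 6\ 9\ 7).$$
The fifth power of this element is a 7-cycle. A transitive group of degree 12 containing a 7-cycle is primitive, because a nontrivial block system has at most six blocks, each of size at most six. Jordan's theorem gives (3). ∎

Call the two boundary spheres the *bottom* and the *top*, and orient $e$ and the $E_i$ upward. Let
$$\varphi:H_1\big(M\setminus(E_3\cup E_4)\big)\to\mathbb Z/5$$
send the positive meridians of $E_3$ and $E_4$ to $1$ and $-1$.

## 5. Changing the winding of the unbranched strands

### 5.1. Seven lists of meridians

Fix a base point in $N\setminus(e\cup\Lambda)$, and let $\rho$ be the monodromy of $p$. Divide the sheets into pairs $I_j=\{2j-1,2j\}$, for $1\le j\le6$. The monodromy of a based positive meridian of $e$ has four cycles, one for each $E_i$.

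Let $\mathcal C_j$ be the set of based positive meridians whose $E_1$-cycle is $(2j-1)$ and whose $E_2$-cycle is $(2j)$. By Proposition 5(3), $\rho(\mathcal C_j)$ consists of all permutations of type $(5,5)$ on the other ten sheets. This set is closed under inversion and generates the perfect group $A_{10}$. Hence every even permutation fixing $I_j$ pointwise is the monodromy of a word in $\mathcal C_j^{\pm1}$ with exponent sum zero.

Choose lists of based meridians as follows.

* $L_0$ consists of five copies of a positive meridian whose $E_3$-cycle contains 1 and whose $E_4$-cycle contains 2.
* $L_1$ consists of two elements of $\mathcal C_1$ with mutually inverse monodromies.
* For $2\le j\le6$, $L_j$ is a word in $\mathcal C_j^{\pm1}$ with exponent sum zero. Its total monodromy is $(1\ 2)$ times the transposition of one pair other than $I_1$ and $I_j$.

The total monodromy of every list preserves each of the six pairs. For $L_0$ and $L_1$ it is trivial.

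**Lemma 6.** *There is a ball $B\subset\operatorname{int}N\setminus\Lambda$, meeting $e$ in a trivial tangle of at least three arcs, with the following properties.*

1. *There is a disc $D\subset\partial B$, with the base point on its boundary, which misses some point of $e\cap\partial B$. It contains disjoint discs $D_0,\dots,D_6$ that cover $D\cap e$. The standard generators of $\pi_1(D_j\setminus e)$, based along a path in $D$ outside these discs, are the entries of $L_j$.*
2. *The exterior of $p^{-1}(B\cup e)$ in $M$ is excellent.*

*Proof.* Take a small ball $B_0$ disjoint from the branch set, with the base point on its boundary. Let $N'$ be the exterior of $B_0\cup e$, and let $M'=p^{-1}(N')$. The boundary of $N'$ consists of $\partial B_0$ and an outer sphere, which contains the tube around $e$. Triangulate so that $M'\to N'$ is simplicial and $\Lambda$ lies in the 1-skeleton. Pass to second barycentric subdivisions.

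For each entry of each list, choose an arc from $\partial B_0$ to the tube, in the homotopy class of the path defining that meridian. Add further arcs from $\partial B_0$ to the outer sphere. Arrange that the arcs are disjoint, miss the 1-skeleton, are transverse to the triangles, and together meet every triangle at least twice, including the boundary triangles.

By (M1), we can homotope the arcs inside each tetrahedron so that their exterior in that tetrahedron is excellent. This does not change their homotopy classes in $N'\setminus\Lambda$. Each tetrahedron of $M'$ maps homeomorphically, so the lifted arcs also have excellent exterior in each tetrahedron.

Now assemble $M'$. Its handles are the stars, in the second subdivision, of the vertices of the first. Each is a cone on a triangulated sphere or disc, and can be built one tetrahedron at a time by shelling that surface. Then attach the handles in order of index. At each step the exteriors are glued along a subsurface made of punctured triangles. The rest of their boundaries consists of punctured triangles and annuli. So (M2) applies at each step, and the lifted arcs have excellent exterior in $M'$.

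Slide the outer endpoints of the added arcs onto the tube, avoiding $\Lambda$ and the other endpoints. This isotopy lifts to $M'$. Extend all the arcs to $e$, and let $B$ be $B_0$ together with thin fingers along them. Then (2) holds, and the tip of each finger meets $e$ in one trivial arc.

Loops on $\partial B$ that run along a finger and encircle the two ends of this arc give the corresponding meridian and its inverse. Choose the appropriate end for each entry of each list. The paths to these ends can be chosen disjoint and in any prescribed order, since their routes on $\partial B_0$ do not affect their homotopy classes. Regular neighbourhoods give the discs in (1). ∎

### 5.2. Regluing

Put $\Sigma=\partial B\setminus e$ and $S=p^{-1}(\partial B)$. Call the points of $e\cap\partial B$ and their preimages *marked*.

Let $h$ be an orientation-preserving homeomorphism of $\partial B$ with a chosen lift $\tilde h$ to $S$, both fixing all marked points. Cutting out $B$ and $p^{-1}(B)$ and regluing by these maps gives a branched covering $M_h\to N_h$. It is unchanged at the boundary and satisfies Proposition 5(2). Let $Y(h)$ be the complement of the four strands in $M_h$.

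Call $h$ *inert* if it comes with an isotopy from $\tilde h$ to the identity that fixes the points of $E_3\cup E_4$. The points of $E_1\cup E_2$ may move. Spreading this isotopy over a collar of $S$ identifies $(M_h,E_3\cup E_4)$ with $(M,E_3\cup E_4)$, by the identity on the boundary. The other two strands become arcs $E_1^h,E_2^h$ in $M$ with the same endpoints as $E_1,E_2$. Define
$$\kappa_i(h)=\varphi(E_i^h-E_i)=\sum_{u\in E_i\cap S}\varepsilon(u)\,\varphi(\ell_u),\qquad i=1,2. \tag{1}$$
Here $\ell_u$ is the loop traced by $u$ during the isotopy, and $\varepsilon(u)$ is the sign of the intersection, for a suitable coorientation of $S$. The inverse of $h$ is inert, with $\kappa_i(h^{-1})=-\kappa_i(h)$.

**Lemma 7.** *There is an inert $\beta$, nontrivial in the mapping class group of $\Sigma$, with $\kappa_1(\beta)\ne\kappa_2(\beta)$.*

*Proof.* Let $R=D\setminus\bigcup_j\operatorname{int}D_j$. For $i=0,2,3,4,5,6$, join $D_1$ to $D_i$ by disjoint arcs in $R$. Let $T_i$ be the Dehn twist about the boundary of a neighbourhood of the union of $D_1$, $D_i$ and the arc between them. Set
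$$\beta=[[[[[T_0,T_2],T_3],T_4],T_5],T_6].$$

*Filling a disc trivializes $\beta$.* For $j\ge2$, the twist $T_j$ is a boundary twist of $R\cup D_j$, hence central in its mapping class group. In $R\cup D_1$, every $T_i$ is a boundary twist. So for each $1\le j\le6$, the map $\beta$ is isotopic to the identity on $R\cup D_j$, fixing the boundary and ignoring marked points.

*The lift.* The monodromy over $R$ preserves the six pairs. Thus $p^{-1}(R)$ is a disjoint union of double covers $R_1,\dots,R_6$, some possibly trivial, where $R_j$ uses the sheets $I_j$. Each $T_i$ acts trivially on $H_1(R)$, so it has a unique lift to $R_j$ that is the identity over $\partial D$. Over each other boundary circle this lift is the identity or the deck involution. The resulting lift of the commutator $\beta$ is therefore the identity on all of $\partial R_j$. Extend these lifts by the identity to obtain $\tilde\beta$ on $S$.

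*The isotopy.* Every entry of $L_j$ fixes $I_j$ pointwise, for $1\le j\le 6$. So the part of $p^{-1}(D_j)$ attached to $R_j$ consists of two discs mapping homeomorphically. Adding them to $R_j$ gives an unbranched double cover $R_j^+$ of $R\cup D_j$. The six surfaces $R_j^+$ are disjoint and miss $E_3\cup E_4$. Lift the isotopy on $R\cup D_j$ to $R_j^+$, separately for each $j$. This shows that $\beta$ is inert.

*The winding.* Only the marked points in the twelve added discs move, and points in the same disc trace freely homotopic loops. One of the two discs in $R_j^+$ meets only $E_1$, and the other meets only $E_2$. In each disc, the sum of the signs $\varepsilon(u)$ is the exponent sum of $L_j$, up to one global sign. This sum is 0 for $j\ge2$ and 2 for $j=1$.

Let $w$ be the loop traced by a point of $D_1$ during the isotopy in $R\cup D_1$. Let $H<\pi_1(R\cup D_1)$ be the index-two subgroup corresponding to $R_1^+$. For $x\in H$, let $x_1,x_2$ be its lifts starting on sheets 1 and 2, and put $\delta(x)=\varphi(x_1)-\varphi(x_2)$. By (1),
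$$\kappa_1(\beta)-\kappa_2(\beta)=\pm2\,\delta(w).$$

In $R\cup D_1$ with one point of $D_1$ marked, $T_i$ is a central element times the point push along a simple loop $d_i$ around $D_i$ [FM, §4.2]. So $w$ is the iterated commutator of $d_0,d_2,\dots,d_6$, up to conventions about order and inverses that only affect signs below.

The map $\delta$ is a homomorphism, and $\delta(yxy^{-1})=-\delta(x)$ for $y\notin H$. Hence
$$\delta([x,y])=\pm2\,\delta(x)\qquad(x\in H,\ y\notin H).$$
By the choice of the lists, $d_2,\dots,d_6\notin H$. Also $d_0\in H$, and its two lifts are meridians of $E_3$ and $E_4$ with the same sign, so $\delta(d_0)=\pm2$. Thus $\delta(w)=\pm2^6$, and
$$\kappa_1(\beta)-\kappa_2(\beta)=\pm2^7\ne0\quad\text{in }\mathbb Z/5.$$

Finally, forget all marked points of $\partial B$ except one in each $D_j$ and one outside $D$. Then $\beta$ becomes the point push along a nontrivial element of the free group on $d_0,d_2,\dots,d_6$. It is nontrivial by the Birman exact sequence. ∎

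## 6. Making the result hyperbolic

Call an orientation-preserving homeomorphism $g$ of the marked sphere $\partial B$ *admissible* if it has a lift that fixes all marked points and acts trivially on $H_1(S\setminus(E_3\cup E_4);\mathbb Z/5)$. Every orientation-preserving homeomorphism of the marked sphere has an admissible power, since $\Sigma$ has only finitely many covers of degree 12.

If $h$ is inert and $g$ is admissible, then $ghg^{-1}$ is inert, by conjugating the isotopy. Formula (1) gives $\kappa_i(ghg^{-1})=\kappa_i(h)$.

**Lemma 8.** *There is a pants decomposition $P$ of $\Sigma$ such that $B\setminus(e\cup P)$ is a piece.*

*Proof.* Draw the trivial tangle as $n\ge3$ chords of the equatorial disc of $B$, cutting off disjoint bigons from a central region. Let $o_1,\dots,o_n$ be the segments of the equator that belong to the bigons. Triangulate an $n$-gon with vertices $o_1,\dots,o_n$. Realize its $2n-3$ edges as disjoint arcs in the upper hemisphere with ends on these segments. Doubling the arcs across the equator gives a pants decomposition $P$.

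In the upper half-ball, collapse the chords and these arcs to ideal vertices. The result is a checkerboard-coloured polyhedron. Its black faces are triangles in the hemisphere, and its white faces lie in the equatorial disc. The tangency graph of the white faces is the triangulated $n$-gon with one extra vertex joined to every $o_i$. This is the 1-skeleton of a simplicial triangulation of $S^2$.

By the Koebe–Andreev–Thurston theorem [Th, Chapter 13], the polyhedron has a right-angled ideal realization. Its double along the white faces is the required piece. ∎

**Proposition 9.** *Let $\beta$ be inert and nontrivial in the mapping class group of $\Sigma$. Then some admissible conjugate $h$ of $\beta$ makes $Y(h)$ a piece. Its boundary carries the metric pulled back from the modular orbifold.*

*Proof.* The pure mapping class group of a punctured sphere is torsion-free, and a mapping class that fixes two filling curves has finite order. So the curves fixed by $\beta$ form a set of diameter at most 2 in the curve graph. Pseudo-Anosov maps have positive translation length on this graph [MM]. After conjugating $\beta$ by a high admissible power of one, we may therefore assume that $\beta$ fixes no curve of $P$.

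Distinct curves of $P$ partition the punctures differently, and $\beta$ fixes every puncture. Hence $P$ and $\beta(P)$ have no curve in common.

Let $T$ be the product of the Dehn twists about the curves of $P$. When $m$ is divisible by $5\cdot12!$, the map $T^m$ lifts to a product of fifth powers of twists about the curves of $p^{-1}(P)$. So $T^m$ is admissible. Put $h_m=T^m\beta T^{-m}$.

Perform the three regluings $T^m,\beta,T^{-m}$ on three parallel copies of $\partial B$. Remove from $Y(h_m)$ the preimages of $P$ on the first and third copies. The resulting manifold $U$ does not depend on $m$. The preimages of the pairs of pants on those two copies cut $U$ into three parts.

* The inner part is a finite cover of the piece in Lemma 8.
* The middle part is a finite cover of a piece given by (T2), since $P$ and $\beta(P)$ share no curve.
* The outer part is the excellent manifold of Lemma 6(2) with some boundary annuli removed, namely those along $p^{-1}(e)$ and $p^{-1}(P)$. Every component of its remaining boundary has negative Euler characteristic. By (M2), its double is the interior of an excellent manifold bounded by tori. By (T1), it is a piece.

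Each part is a finite orbifold cover of the corresponding part of the base. The gluing maps cover homeomorphisms between thrice-punctured spheres, so by Lemma 2 they are isotopic to isometries. Thus $U$ is a piece.

The manifold $Y(h_m)$ is obtained by Dehn filling the torus cusps of $U$. On each cusp, distinct values of $m$ give distinct slopes. By (T1), $Y(h_m)$ is a piece for large $m$. The last assertion follows from Lemma 2 and Proposition 5(2). ∎

## 7. Proof of the theorem

A *block* is a piece that is the complement of twelve arcs in $S^2\times I$, each running from one end to the other, together with isometric identifications of both ends with $X$. The identifications must be compatible with the product orientation.

A block determines a permutation of the punctures of $X$. Stacking blocks composes their permutations. We may also change the identification at either end by an element of $A_5$.

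**Lemma 10.** *There is a block $Y$ whose permutation is a 5-cycle.*

*Proof.* Apply Proposition 9 to the map $\beta$ of Lemma 7 and to $\beta^{-1}$. This gives inert maps $h_\pm$ such that $Y(h_\pm)$ are pieces and $\kappa_i(h_\pm)=\pm\kappa_i$, where $\kappa_1\ne\kappa_2$.

Let $\widehat Y_\pm$ be their 5-fold cyclic covers defined by $\varphi$. By Proposition 5(1), the cyclic cover of $M$ branched along $E_3\cup E_4$ is $S^2\times I$. So each $\widehat Y_\pm$ is the complement of twelve arcs running from bottom to top. By Lemma 3, its boundary components are isometric to $X$.

Glue $\widehat Y_+$ to the mirror image of $\widehat Y_-$ by the identity of their common top boundary. Both ends of the result are copies of the same bottom boundary, which we identify with $X$. Let $r$ be the deck rotation of this surface.

The two strands over $E_3$ and $E_4$ return to their starting punctures. By the definition of $\kappa_i$, the five punctures over $E_i$ are permuted by
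$$r^{\kappa_i(h_+)-\kappa_i(h_-)}=r^{2\kappa_i}\qquad(i=1,2).$$
Change the identification at the far end by the isometry $r^{-2\kappa_2}$. The permutation is now a 5-cycle on the punctures over $E_1$, and it fixes the other seven. ∎

Let $\theta$ be this 5-cycle. The group $\langle\theta,A_5\rangle$ is transitive on the twelve punctures, and we claim it is primitive. In a nontrivial invariant partition, $\theta$ must preserve each part, since otherwise it would move at least ten points. Its support then lies in one part, so there are two parts of size 6. This is impossible, because the transitive group $A_5$ has no subgroup of index 2.

By Jordan's theorem, $\langle\theta,A_5\rangle\supset A_{12}$. Since $\theta^5=1$, **every even permutation is the permutation of a nonempty stack of copies of $Y$**, glued by icosahedral rotations.

**The knots.** Number the punctures so that the arcs of $C$ pair them as
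$$\Pi=\{1,2\},\{3,4\},\dots,\{11,12\}.$$
Choose a permutation $\pi$ that takes $\Pi$ to the pairing
$$\Pi'=\{2,3\},\{4,5\},\dots,\{12,1\}.$$
We can choose $\pi$ even, since the transposition $(1\ 2)$ preserves $\Pi$. Let $W$ be a stack of copies of $Y$ with permutation $\pi$.

For each positive $n$ congruent to 1 modulo the order of $\pi$, form
$$Z_n=C\cup\underbrace{W\cup\dots\cup W}_{n}\cup\overline C,$$
where $\overline C$ is the mirror image of $C$. All gluings are isometries, so $Z_n$ is a complete finite-volume hyperbolic manifold without boundary.

Restoring the arcs gives two balls joined by copies of $S^2\times I$, which is $S^3$. The stack has permutation $\pi^n=\pi$, and $\Pi\cup\Pi'$ is a single cycle, so the arcs join into one circle. Thus $Z_n=S^3\setminus K_n$ for a knot $K_n$. These knots are distinct, because
$$\operatorname{vol}Z_n=2\operatorname{vol}C+n\operatorname{vol}W.$$

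**The trace field.** By Lemma 1, the trace field of $K_n$ is the compositum
$$k=k(C)\,k(Y)\,k(\overline C).$$
This does not depend on $n$, which proves (1).

**The surfaces.** The $n+1$ displayed gluing surfaces in $Z_n$ are disjoint, separating, totally geodesic copies of $X$ with meridional punctures. This proves (3).

**Commensurability.** Let $A$ be the total normalized cusp area of $W$. With the meridian normalized to 1, the imaginary part of the cusp shape of $K_n$ is the area of its cusp torus, namely
$$\frac{252}{25}+nA.$$
If this lay in $\sqrt3\,\mathbb Q$ for two values of $n$, then so would $252/25$. Hence, apart from at most one $n$, the cusp field of $K_n$ is not $\mathbb Q(\sqrt{-3})$.

Such a knot is not the figure-eight knot, so it is non-arithmetic [R]. Its complement covers no orbifold with a $(2,3,6)$ or $(3,3,3)$ cusp. By Hoffman [H, Theorem 1.1], no hyperbolic knot complement covers an orbifold with a $(2,4,4)$ cusp. A non-arithmetic knot complement that covers no orbifold with one of these three cusp types has no hidden symmetries [NR, Proposition 9.1]. Its oriented commensurability class then contains at most three knot complements [BBCW, Theorem 1.2].

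So infinitely many of the $Z_n$ are pairwise incommensurable. Passing to this subfamily proves (2) and completes the proof. ∎

**Remark.** Infinitely many fields $k$ occur. Let $m\to\infty$ in the construction of $h_+$, keeping all other choices fixed. The corresponding knots $K_1$ have bounded volume and arbitrarily short closed geodesics, so there are infinitely many of them. Jeon [J] shows that only finitely many hyperbolic 3-manifolds have bounded volume and bounded trace field degree. Hence the degrees $[k:\mathbb Q]$ are unbounded. The theorem itself does not use [J].

## References

[AS] C. Adams and E. Schoenfeld, *Totally geodesic Seifert surfaces in hyperbolic knot and link complements I*, Geom. Dedicata 116 (2005).

[BBCW] M. Boileau, S. Boyer, R. Cebanu and G. S. Walsh, *Knot commensurability and the Berge conjecture*, Geom. Topol. 16 (2012).

[C+] E. Chesebro, M. Chu, J. DeBlois, N. R. Hoffman, P. Mondal and G. S. Walsh, *Mixed-platonic 3-manifolds*, arXiv:2407.01708.

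[CD1] E. Chesebro and J. DeBlois, *Trace fields and commensurability of link complements*, arXiv:0708.1184.

[CD2] E. Chesebro and J. DeBlois, *Algebraic invariants, mutation, and commensurability of link complements*, Pacific J. Math. 267 (2014).

[DGH] J. DeBlois, A. Gharagozlou and N. R. Hoffman, *Knot complements decomposing into prisms*, arXiv:2507.01263.

[FM] B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[H] N. R. Hoffman, *Cusp types of quotients of hyperbolic knot complements*, Proc. Amer. Math. Soc. Ser. B 9 (2022).

[J] B. Jeon, *Hyperbolic three manifolds of bounded volume and trace field degree*, I and II, arXiv:1305.0611 and arXiv:1409.2069.

[MM] H. Masur and Y. Minsky, *Geometry of the complex of curves I: hyperbolicity*, Invent. Math. 138 (1999).

[Mo] J. Morgan, *On Thurston's uniformization theorem for three-dimensional manifolds*, in *The Smith Conjecture*, Academic Press, 1984.

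[My] R. Myers, *Excellent 1-manifolds in compact 3-manifolds*, Topology Appl. 49 (1993).

[NR] W. D. Neumann and A. W. Reid, *Arithmetic of hyperbolic manifolds*, in *Topology '90*, de Gruyter, 1992.

[NT] W. D. Neumann and A. Tsvietkova, *Intercusp geodesics and the invariant trace field of hyperbolic 3-manifolds*, Proc. Amer. Math. Soc. 144 (2016); arXiv:1402.5582.

[R] A. W. Reid, *Arithmeticity of knot complements*, J. London Math. Soc. 43 (1991).

[Th] W. P. Thurston, *The Geometry and Topology of Three-Manifolds*, Princeton lecture notes, 1978–80.
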